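\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\mC}{\mathbb C}
\newcommand{\mR}{\mathbb R}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fr}{\mathfrak r}
\newcommand{\rd}{\mathrm d}
\newcommand{\id}{\mathrm{id}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}

\title[The $C^1$ equivalences of a geometric structure]{The $C^1$ equivalences of a first-order geometric structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ and $S'$ be real-analytic geometric structures of first order, such as tensor fields, distributions, CR structures or $G$-structures. We prove that if a $C^1$-diffeomorphism carries one to the other, then they are analytically equivalent at corresponding points of a dense open set. For $C^\infty$-smooth structures we obtain formal equivalence at generic points, so differential invariants of every order are $C^1$ invariants. No assumption of finite type, ellipticity or homogeneity is made. The main tool is a parabolic flow of mappings whose velocity is a sum of brackets of approximate infinitesimal symmetries.
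\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $\Sigma$ be a manifold with a smooth right action $(s,A)\mapsto s\cdot A$ of $\GL_n(\mR)$. (Smooth always means $C^\infty$.) A \textbf{structure of type $\Sigma$} on an $n$-manifold $M$ is a smooth equivariant map from the frame bundle of $M$ to $\Sigma$. In coordinates it is a $\Sigma$-valued function $S$, and it pulls back under a diffeomorphism $g$ by the rule
\begin{equation}\label{eq:pullback}
  (g^*S)(z)=S(g(z))\cdot Dg(z).
\end{equation}
We call the structure analytic if $M$, $\Sigma$, the action and $S$ are all real-analytic. A linear representation $\Sigma$ gives tensor fields. The Grassmannians of $\mR^n$ and $\mC^n$ give distributions and CR structures. The coset space of a closed subgroup $G$ gives $G$-structures. A finite list of structures is again a structure.

Formula \eqref{eq:pullback} involves one derivative of $g$. Given structures $S$ on $M$ and $S'$ on $M'$ of the same type, we may therefore call a $C^1$-diffeomorphism $f:M\to M'$ a \textbf{$C^1$ equivalence} if $f^*S'=S$. Cartan's method of equivalence \cite{Cartan} classifies analytic structures near generic points by their differential invariants; see \cite{Malgrange} for a modern account. The invariants are found by differentiating the equation $f^*S'=S$ many times, so the method does not apply to a $C^1$ equivalence. This leaves a basic question. Can structures that Cartan's method tells apart be $C^1$ equivalent? We show that they cannot.

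We first say which points are generic. For a vector field $W$ with flow $\exp\lambda W$, let $L_WS=\frac{\rd}{\rd\lambda}\big|_{\lambda=0}(\exp\lambda W)^*S$. For $x\in M$ set
\[
  \fr^k(x)=\{\,j^{k+1}W(x) \;:\; j^k(L_WS)(x)=0\,\}.
\]
For $0\le q\le k+1$ let $\fr^k_q(x)$ be the image of $\fr^k(x)$ in the space of $q$-jets. The point $x$ is \textbf{$k$-regular} if $\dim\fr^j_q$ is constant near $x$ for all $j\le k$ and $q\le j+1$. It is \textbf{regular} if it is $k$-regular for every $k$. Each of these dimensions is a difference of ranks of smooth bundle maps. Hence the $k$-regular points form a dense open set, and the regular points form a residual set. Every point of a locally homogeneous structure is regular.

\begin{thm}\label{thm:main}
Let $f:M\to M'$ be a $C^1$ equivalence between smooth structures $S$ and $S'$, and let $x\in M$.
\begin{enumerate}[(i)]
\item If $x$ is $k$-regular, there is a germ $h$ of a smooth diffeomorphism with
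\[
  j^1h(x)=j^1f(x)\quad\text{and}\quad j^k(h^*S')(x)=j^kS(x).
\]
If $x$ is regular, one germ $h$ serves for all $k$.
\item If $S$ and $S'$ are analytic, there is a dense open set $\Omega\subset M$, containing all regular points, with the following property. At each $x\in\Omega$ there is a germ $h$ of an analytic diffeomorphism with $j^1h(x)=j^1f(x)$ and $h^*S'=S$.
\end{enumerate}
\end{thm}

\noindent The proof is completed in Section \ref{sec:equiv}. By (i), a function of $k$-jets of structures that is invariant under smooth changes of coordinates takes equal values at $x$ and $f(x)$ whenever $x$ is $k$-regular. If the function is continuous, this holds at every point. We record two other consequences.

\begin{cor}\label{cor:cr}
Let $f:M\to M'$ be a CR diffeomorphism of class $C^1$ between real-analytic CR submanifolds of $\mC^N$. Then the germs $(M,x)$ and $(M',f(x))$ are biholomorphically equivalent for all $x$ in a dense open subset of $M$.
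\end{cor}

\begin{cor}\label{cor:flat}
If a smooth structure is constant in some $C^1$ chart, then near each point of that chart it is constant in a smooth chart.
\end{cor}

Baouendi, Rothschild and Zaitsev \cite[Corollary 14.1]{BRZ} proved that, outside an explicit proper subvariety, germs of real-analytic CR submanifolds are biholomorphically equivalent if they are CR equivalent of class $C^k$ for \emph{every} $k$. Corollary \ref{cor:cr} needs only $k=1$, though its exceptional set may be larger. Some exceptional set is necessary even for smooth CR diffeomorphisms \cite{KL}.

For several classes of structures, Theorem \ref{thm:main} is known because $f$ itself is known to be smooth. This is classical for Riemannian metrics; see \cite{CH}. For the horizontal distribution of a rigid Carnot group, smoothness was proved for $C^2$ mappings by Ottazzi and Warhurst \cite{OW}. For $C^1$ mappings it is due to Austin \cite{Austin} in the flat $(2,3,5)$ case and to Lelmi \cite{Lelmi} in general. These three papers transport infinitesimal symmetries by $f$, show that the resulting rough fields solve the linear symmetry equations, and use that the solution space is finite-dimensional. In general no such regularity theorem is available. Foliations, volume forms and symplectic forms all have $C^1$ automorphisms that are not smooth. For the last two there are approximation theorems, due to Avila \cite{Avila} and Zehnder \cite{Zehnder}, but these structures have no local invariants. We know of no earlier result that covers arbitrary structures.

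Mollifying $f$ does not settle the matter. Let $\omega$ be the modulus of continuity of $Df$. Since the equation $f^*S'=S$ is nonlinear, convolution at scale $r$ may violate it by as much as $\omega(r)^2$. To compare $k$-jets we need an error $o(r^k)$, and $\omega$ can tend to zero arbitrarily slowly.

We use a nonlinear smoothing instead. Suppose for a moment that $X_i$ and $Y_i$ are frames of infinitesimal symmetries of $S$ and $S'$. If $g$ is an equivalence, then the transported fields $g^*Y_i$ are symmetries of $S$, as in \cite{OW,Austin,Lelmi}. So are their brackets with the $X_i$. The evolution
\begin{equation}\label{eq:flow}
  \partial_\tau g=Dg\,\sum_i\,[\,g^*Y_i,\,X_i\,]
\end{equation}
should therefore keep $g$ an equivalence. It is formally similar to the double bracket flow of Brockett \cite{Brockett}. The useful fact is that \eqref{eq:flow} is parabolic whenever $g^*Y_i$ is close to $X_i$.

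A general structure has no symmetries, so we work with fields that are symmetries to finite order at one point. They span only the level sets of the invariants, and \eqref{eq:flow} smooths only along those level sets. This is enough to write the smoothed map, up to a negligible error, as the time-one map of a vector field. That field approximately solves a \emph{linear} equation, whose compatibility conditions can be read off by integration by parts. Section \ref{sec:flow} carries this out. Section \ref{sec:jets} collects the facts about jets that allow an induction on the order.

\section{Jets of equivalences at a regular point}\label{sec:jets}

Throughout, $f$ is a $C^1$ equivalence between smooth structures $S$ and $S'$. Objects attached to $S'$ carry a prime. In local computations we use a chart of $\Sigma$ and regard structures as vector-valued functions. With $\iota(s)B=\frac{\rd}{\rd\lambda}\big|_{\lambda=0}\,s\cdot e^{\lambda B}$ we have
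\begin{equation}\label{eq:lie}
  L_WS=DS\,W+\iota(S)\,DW .
\end{equation}
This is a field of tangent vectors to $\Sigma$ along $S$. Such a field $\ell$ pulls back by
\[
  (g^*\ell)(z)=\partial_s\big(s\cdot Dg(z)\big)\big|_{s=S(g(z))}\;\ell(g(z)).
\]
The matrix on the right is $I+O(|Dg(z)-I|)$. We have $g^*(L_WS)=L_{g^*W}(g^*S)$ and
\begin{equation}\label{eq:integral}
  (\exp W)^*S-S=\int_0^1(\exp\lambda W)^*(L_WS)\,\rd\lambda .
\end{equation}
In particular, let $k\ge1$, let $W=O(|z|^2)$ satisfy $L_WS=O(|z|^k)$, and let $T$ be a structure with $T-S=O(|z|^k)$. Then
\begin{equation}\label{eq:correct}
  (\exp W)^*T=T+L_WS+O(|z|^{k+1}).
\end{equation}

The $l$-jets at $0$ of diffeomorphisms tangent to the identity form a unipotent group. Each of them is thus the $l$-jet of $\exp W$ for a polynomial field $W=O(|z|^2)$.

\begin{lem}\label{lem:unipotent}
Let $W=O(|z|^2)$. Then $j^k((\exp W)^*S)(0)=j^kS(0)$ if and only if $j^k(L_WS)(0)=0$.
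\end{lem}

\begin{proof}
The jet $j^k((\exp\lambda W)^*S)(0)$ is a polynomial in the derivatives of $\exp\lambda W$ at $0$ of orders $2,\dots,k+1$. Hence it is a polynomial in $\lambda$. Under the first condition it is constant on the integers, so its derivative at $\lambda=0$ vanishes. The converse follows from \eqref{eq:integral}.
\end{proof}

Let $J^q$ be the manifold of $q$-jets of local diffeomorphisms from $M$ to $M'$. Let $\cR^k\subset J^{k+1}$ consist of the jets $j^{k+1}h(x)$ for which
\begin{equation}\label{eq:Rk}
  j^k(h^*S'-S)(x)=0.
\end{equation}
A \textbf{$k$-lift} of $f$ at $x$ is an element of $\cR^k$ lying over $j^1f(x)$. The jet $j^1f(x)$ is itself a $0$-lift.

\begin{lem}\label{lem:closed}
Let $\Omega\subset M$ be an open set of $k$-regular points, and suppose $f$ has $k$-lifts at a dense set of points of $\Omega$. Then $f$ has a $k$-lift at every point of $\Omega$. Moreover, each $k$-lift at a point of $\Omega$ extends to a continuous field of $k$-lifts near that point.
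\end{lem}

\begin{proof}
We use induction on $k$, the case $k=0$ being clear. Let $H_0$ be a $(k+1)$-jet at $x_0\in\Omega$ lying over a $(k-1)$-lift. By the inductive hypothesis such a jet exists, and it extends to a continuous field $x\mapsto j^{k+1}h_x(x)$ of jets lying over $(k-1)$-lifts. Put
\[
  \sigma_x=j^k(h_x^*S'-S)(x),\qquad
  I_x=\{\,j^k(L_WS)(x) \;:\; j^1W(x)=0\,\}.
\]
The terms of $\sigma_x$ of degree less than $k$ vanish. By $k$-regularity the spaces $I_x$ form a smooth vector bundle.

Suppose $\tilde h$ represents a $k$-lift at $x$. Then $\gamma=\tilde h^{-1}\circ h_x$ is tangent to the identity at $x$, and $j^k(\gamma^*S-S)(x)=\sigma_x$. Write the $(k+1)$-jet of $\gamma$ as that of $\exp W$ with $j^1W(x)=0$. Lemma \ref{lem:unipotent} gives $j^{k-1}(L_WS)(x)=0$, and then \eqref{eq:correct} gives $\sigma_x\in I_x$. By density and continuity, $\sigma_x\in I_x$ for all $x$ near $x_0$.

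A right inverse of the bundle map defining $I_x$ now provides jets of fields $W_x$, continuous in $x$ and linear in $\sigma_x$, with $j^1W_x(x)=0$ and $j^k(L_{W_x}S)(x)=\sigma_x$. By \eqref{eq:correct}, the maps $h_x\circ\exp(-W_x)$ represent a continuous field of $k$-lifts. If $H_0$ was a $k$-lift, then $\sigma_{x_0}=0$ and this field passes through $H_0$.
\end{proof}

\begin{lem}\label{lem:manifold}
Suppose $x_0$ is $k$-regular for $S$, $f(x_0)$ is $k$-regular for $S'$, and $H$ is a continuous field of $k$-lifts near $x_0$.
\begin{enumerate}[(i)]
\item There are smooth submersions $\theta$ near $x_0$ and $\theta'$ near $f(x_0)$, with values in the same Euclidean space, such that $\theta'\circ f=\theta$, $\ker\rd\theta=\fr^k_0$ and $\ker\rd\theta'=\fr'^{\,k}_0$.
\item Near $H(x_0)$ the set $\cR^k$ is a submanifold, analytic if $S$ and $S'$ are, whose ideal is generated by the equations \eqref{eq:Rk}. Its projection to $M$ is a submersion, and its projection to $J^q$ has constant rank for each $q\le k+1$.
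\end{enumerate}
\end{lem}

\begin{proof}
Let $\pi:\cF\to M$ be the principal bundle of $(k+1)$-jets at $0$ of local diffeomorphisms $F$ from $\mR^n$ to $M$. Define $\Phi(F)=j^k(F^*S)(0)$. This map is equivariant for the structure group of $\cF$. The tangent space to $\cF$ at a point over $x$ is the space of $(k+1)$-jets of vector fields at $x$, and under this identification $\ker\rd\Phi=\fr^k(x)$. So $\Phi$ has constant rank near a chosen $F_0\in\pi^{-1}(x_0)$, and is there a submersion onto a submanifold $\cQ$. Likewise $\Phi'$ is a submersion onto a submanifold $\cQ'$ near $H(x_0)\circ F_0$. The map $F\mapsto H(\pi F)\circ F$ is a local homeomorphism from $\cF$ to $\cF'$, and
\begin{equation}\label{eq:PhiH}
  \Phi'\big(H(\pi F)\circ F\big)=\Phi(F).
\end{equation}
Since submersions are open, $\cQ$ and $\cQ'$ have the same germ at $\Phi(F_0)$.

Sections of $\fr^k$ are the invariant vector fields on $\cF$ annihilated by $\rd\Phi$. They are closed under brackets, and their projections to $M$ span $\fr^k_0$. By the Frobenius theorem $\fr^k_0=\ker\rd\theta$ for a submersion $\theta$. The map $\theta\circ\pi$ is locally constant on the fibers of $\Phi$, so it equals $\bar\theta\circ\Phi$ for a submersion $\bar\theta$ on $\cQ$. The kernel of $\rd\bar\theta$ is $\rd\Phi(\ker\rd\pi)$, which is the tangent space to the orbit of the structure group. The same construction for $S'$ gives a submersion $\bar\theta'$ on $\cQ$ with the same kernel. After composing $\theta'$ with a diffeomorphism we have $\bar\theta'=\bar\theta$. Now (i) follows from \eqref{eq:PhiH}.

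For (ii), let $F(x)$ be the section of $\cF$ given by a chart, and take $F_0=F(x_0)$. Identify $j^{k+1}h(x)$ with $(x,h\circ F(x))\in M\times\cF'$. Equation \eqref{eq:Rk} becomes $\Phi'(F')=\Phi(F(x))$. Both sides lie in $\cQ$, and $\Phi'$ is a submersion onto $\cQ$. This proves everything but the last claim. The tangent space to a fiber of $\cR^k\to M$ is $\fr'^{\,k}$, so the projection to $J^q$ has the constant rank $n+\dim\fr'^{\,k}_q$.
\end{proof}

\section{Approximate symmetries and a parabolic flow}\label{sec:flow}

Write $z=(t,y)\in\mR^p\times\mR^d=\mR^n$, where $p\ge0$ and $d\ge1$. We use $D$ for the derivative in all variables and $\nabla$ for the derivative in $y$ alone. A vector field is \textbf{vertical} if its $t$-components vanish, and a map $g$ is vertical if $t\circ g=t$. Let $B_r=\{|t|\le r,\ |y|\le r\}$.

The following data are fixed in this section: an integer $k\ge1$; smooth structures $S,S'$ near $0$ with
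\begin{equation}\label{eq:h1}
  S-S'=O(|z|^k);
\end{equation}
a vertical $C^1$ equivalence $f$ with $f(0)=0$ and $Df(0)=I$; and smooth vertical fields $X_1,\dots,X_d,Y_1,\dots,Y_d$ with
\begin{equation}\label{eq:h2}
  X_i(0)=Y_i(0)=\partial_{y_i},\qquad L_{X_i}S=O(|z|^k),\qquad L_{Y_i}S'=O(|z|^k).
\end{equation}
Our aim is to improve \eqref{eq:h1} by one order through a change of coordinates.

We may alter $X_i$ and $Y_i$ away from the origin so that they are $\mZ^n$-periodic and uniformly as close to $\partial_{y_i}$ as we wish. Consider a vertical map $g=\id+u$ with $u$ periodic, and put
\[
  P=Du,\qquad \Lambda=1+|\nabla P|,\qquad Z_i=g^*Y_i=(Dg)^{-1}\,Y_i\circ g .
\]
Differentiating $Dg\,Z_i=Y_i\circ g$ along $X_i$, we find that \eqref{eq:flow} reads
\[
  \partial_\tau g=\sum_i\Big(D^2g(X_i,Z_i)+Dg\,DX_i\,Z_i-(DY_i\circ g)\,Dg\,X_i\Big).
\]
Since $X_i$ and $Z_i$ are vertical, the right side is vertical and contains no $t$-derivatives of $u$. The equation has the form
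\begin{equation}\label{eq:pde}
  \partial_\tau u=\sum_{j,l}a^{jl}(z,u,\nabla u)\,\partial_{y_j}\partial_{y_l}u+b(z,u,\nabla u),
\end{equation}
where $a$ is the symmetric part of $\sum_iX_i\otimes Z_i$.

Fix small $\epsilon_1,R_1>0$ with the following properties. When $|P|\le\epsilon_1$, we have $\frac12I\le a\le2I$, and $a,b$ are bounded together with each of their derivatives. When $|z|\le2R_1$ and $|A-I|\le\epsilon_1$, the points $S(z)$ and $S'(z)\cdot A$ lie in a fixed compact convex subset of our chart of $\Sigma$.

Given a smooth solution of \eqref{eq:pde} with $|P|\le\epsilon_1$, let
\[
  \cH=\partial_\tau-\sum_{j,l} a^{jl}\,\partial_{y_j}\partial_{y_l}.
\]
This scalar operator is degenerate in $t$, but it obeys the weak maximum principle. Applying $D$ to \eqref{eq:pde} gives
\begin{equation}\label{eq:P}
  \cH P=Q(z,u,P,\nabla P),
\end{equation}
where $Q$ is a polynomial of degree at most two in $\nabla P$. Its coefficients are bounded together with each of their derivatives. In particular $|\cH P|\le C\Lambda^2$.

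The next lemma is a weighted inequality of Bernstein type. Similar weights are used for the Ricci flow of continuous metrics in \cite{Simon}.

\begin{lem}\label{lem:weight}
For each $C_0$ the following holds if $\epsilon\in(0,\epsilon_1)$ is small enough. Suppose $|P|\le\epsilon$ and $|\cH P|\le C_0\Lambda^2$. Then
\begin{equation}\label{eq:P2}
  \cH|P|^2\le1-\tfrac12|\nabla P|^2 .
\end{equation}
If a vector-valued function $E$ and a function $\beta\ge0$ satisfy
\begin{equation}\label{eq:E}
  |\cH E|\le C_0\big(\Lambda|\nabla E|+\Lambda^2|E|\big)+\beta,
\end{equation}
then $w=(\epsilon+|P|^2)|E|^2$ satisfies
\[
  \cH w\le\big(2-\tfrac14|\nabla P|^2\big)|E|^2+\beta|E| .
\]
\end{lem}

\begin{proof}
Since $a\ge\frac12I$, we have $\cH|P|^2\le2\epsilon C_0\Lambda^2-|\nabla P|^2$. This gives \eqref{eq:P2}, because $\Lambda^2\le2+2|\nabla P|^2$. Similarly, with $C_1=2C_0^2+2C_0$,
\[
  \cH|E|^2\le-\tfrac12|\nabla E|^2+C_1\Lambda^2|E|^2+2\beta|E| .
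\]
The cross term in the product rule for $\cH w$ is at most
\[
  16\epsilon\,|\nabla P|\,|E|\,|\nabla E|\le\tfrac{\epsilon}{2}|\nabla E|^2+128\epsilon\,|\nabla P|^2|E|^2 .
\]
As $\epsilon\le\epsilon+|P|^2\le2\epsilon$, we obtain
\[
  \cH w\le\Big(1-\tfrac12|\nabla P|^2+2\epsilon C_1\Lambda^2+128\epsilon|\nabla P|^2\Big)|E|^2+4\epsilon\beta|E| .
\]
The claim follows for small $\epsilon$.
\end{proof}

\begin{pro}\label{pro:smooth}
For each small $\rho>0$ there is a smooth vertical map $g_\rho$ on $B_\rho$, with $g_\rho(0)=0$, such that uniformly on $B_\rho$ as $\rho\to0$,
\[
  Dg_\rho-I=o(1),\qquad \nabla^jDg_\rho=O(\rho^{-j})\ \text{ for each } j,\qquad g_\rho^*S'-S=O(\rho^{k+1}).
\]
\end{pro}

\begin{proof}
The constants called $C_0$ below depend only on $S,S',X_i,Y_i,\epsilon_1,R_1$. We fix $\epsilon\le\frac18$ so that Lemma \ref{lem:weight} applies to them. Other constants may also depend on $\epsilon$ and $f$, but never on $\rho$.

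Cut off $f-\id$ in a small ball about the origin and extend periodically. This gives a vertical $C^1$ map $f_0$, equal to $f$ near $0$, with $|Df_0-I|\le\epsilon/4$ and $|f_0-\id|\le R_1/2$. Choose a smooth vertical map $g^0$, with $g^0-\id$ periodic, such that $\|g^0-f_0\|_{C^1}\le\rho^{k+1}$. We solve \eqref{eq:pde} with initial value $g^0$ for $0\le\tau\le\rho^2$.

For each $t$, equation \eqref{eq:pde} is a strictly parabolic quasilinear system on a torus, with smooth initial data. It has a unique smooth solution for a short time, which depends smoothly on $t$. The solution continues as long as $|\nabla u|\le\epsilon$ and its $y$-derivatives stay bounded; see \cite[Chapter 15]{Taylor}. The estimates of Step 1 therefore give existence up to time $\rho^2$.

\smallskip
\emph{Step 1: derivative bounds.} Initially $|P|\le\epsilon/2$. By \eqref{eq:P2} and the maximum principle, $|P|^2\le\epsilon^2/4+\tau$ for as long as $|P|\le\epsilon$. So $|P|<\epsilon$ throughout, if $\rho$ is small. We claim that
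\begin{equation}\label{eq:bernstein}
  q_j:=|\nabla^jP|\le C_j\,\tau^{-j/2}\qquad(j\ge1).
\end{equation}
Differentiating \eqref{eq:P} gives $|\cH\nabla P|\le C(\Lambda|\nabla^2P|+\Lambda^3)$. Thus $E=\nabla P$ satisfies \eqref{eq:E} with $\beta$ constant. Lemma \ref{lem:weight} yields
\[
  \cH w\le C-\tfrac18|E|^4\le C-w^2 .
\]
Comparison with $\tau^{-1}+\sqrt C$ proves \eqref{eq:bernstein} for $j=1$.

Let $j\ge2$ and assume \eqref{eq:bernstein} in lower orders. To prove it at time $\tau_1$, divide $z$ and $u$ by $\sqrt{\tau_1}$ and divide $\tau$ by $\tau_1$. This preserves the bounds on the coefficients, and now $q_1,\dots,q_{j-1}$ are bounded for $\frac12\le\tau\le1$. On that interval, differentiating \eqref{eq:P} gives $|\cH\nabla^iP|\le C(1+q_i^2+q_{i+1})$ for $i=j-1,j$. Hence
\[
  \cH q_{j-1}^2\le C-\tfrac12q_j^2,\qquad \cH q_j^2\le C(1+q_j^3)-\tfrac12q_{j+1}^2 .
\]
Put $v=(A+q_{j-1}^2)\,q_j^2$. The cross term in $\cH v$ is at most
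\[
  16\,q_{j-1}\,q_j^2\,q_{j+1}\le\tfrac A2q_{j+1}^2+128A^{-1}q_{j-1}^2\,q_j^4 .
\]
For a large constant $A$ we get $\cH v\le C-cv^2$ with $c>0$. As before, $v$ is bounded at time $1$. This proves \eqref{eq:bernstein}.

In particular $|\partial_\tau u|\le C\Lambda\le C\tau^{-1/2}$, so $|g-g^0|\le C\rho$. It follows that $|u|\le R_1$ and
\begin{equation}\label{eq:mu}
  |g(z)|\le C\mu,\qquad\text{where }\mu=(|z|^2+\rho^2)^{1/2}.
\end{equation}

\smallskip
\emph{Step 2: the derivative near the origin.} Let $\eta>0$. Since $Df_0$ is continuous and $Df_0(0)=I$, initially $|P|^2\le\eta+C_\eta\mu^2$. We have $\cH\mu^2\ge-4d$. So \eqref{eq:P2} and the maximum principle give
\[
  |P|^2\le\eta+C_\eta(\mu^2+4d\tau)+\tau .
\]
As $\eta$ is arbitrary, $P=o(1)$ on $B_\rho$ at time $\rho^2$.

\smallskip
\emph{Step 3: the error in the structure.} On $|z|\le R_1$ set $T=g^*S'$ and $E=T-S$. By \eqref{eq:flow}, $\partial_\tau T=\sum_iL_{[Z_i,X_i]}T$. Let $L^T_W$ be the linearization at $T$ of the operator \eqref{eq:lie}, that is,
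\[
  L_W^T\ell=D\ell\,W+\big(\partial_s\iota(T)\,\ell\big)DW .
\]
The commutation rule for Lie derivatives takes the form
\begin{equation}\label{eq:commute}
  L_{[Z,X]}T=L^T_Z(L_XT)-L^T_X(L_ZT).
\end{equation}
This follows by expanding both sides with \eqref{eq:lie}, since $B\mapsto\iota(\cdot)B$ is a homomorphism of Lie algebras. Next,
\[
  L_{X_i}T=L_{X_i}S+DE\,X_i+\Gamma_i(z,T)E,\qquad L_{Z_i}T=g^*(L_{Y_i}S').
\]
Here $\Gamma_i$ is a smooth matrix function with $\Gamma_i(z,T)E=(\iota(T)-\iota(S))DX_i$.

Substitute these expressions into \eqref{eq:commute}. They are differentiated only along the vertical fields $Z_i$ and $X_i$. The second derivatives of $E$ that appear add up to $\sum_iD^2E(X_i,Z_i)=\sum a^{jl}\partial_{y_j}\partial_{y_l}E$. We estimate the other terms using
\[
  |\nabla T|+|DZ_i|+|\nabla Dg|\le C_0\Lambda,
\]
together with \eqref{eq:h2} and \eqref{eq:mu}. The result is
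\[
  |\cH E|\le C_0\Lambda\big(|\nabla E|+|E|\big)+C\big(\mu^{k-1}+\Lambda\mu^k\big).
\]
Since $\Lambda\le C\tau^{-1/2}$ and $\sqrt\tau\le\rho\le\mu$, inequality \eqref{eq:E} holds with $\beta=C\tau^{-1/2}\mu^k$. By Lemma \ref{lem:weight}, the function $w=(\epsilon+|P|^2)|E|^2$ satisfies
\begin{equation}\label{eq:w}
  \cH w\le\frac{C}{\rho\sqrt\tau}\,\big(w+\mu^{2k+2}\big).
\end{equation}

We also have $|\cH\mu^{2k+2}|\le C\mu^{2k}\le C\rho^{-1}\tau^{-1/2}\mu^{2k+2}$. Consequently, for a large constant $K$ and every $A\ge1$, the function
\[
  \bar w=A\,e^{K\sqrt\tau/\rho}\,\mu^{2k+2}
\]
is a strict supersolution of \eqref{eq:w} for $\tau>0$. At time $0$ we have $E=O(\rho^{k+1})$ on the fixed neighborhood of the origin where $f_0=f$, because $f^*S'=S$. Also $E$ is bounded on $|z|\le R_1$ at all times. So we can choose $A$, independent of $\rho$, such that $w<\bar w$ when $\tau=0$ and when $|z|=R_1$. The maximum principle gives $w\le\bar w$. Hence $|E|\le C\mu^{k+1}$.

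\smallskip
\emph{Step 4: restoring the origin.} Let $g$ now be the solution at time $\rho^2$. The point $g(0)$ lies in $\{t=0\}$ and is $O(\rho)$. By the inverse function theorem there is $c\in\mR^d$, with $c=O(\rho)$, such that $\psi=\exp(\sum c_iY_i)$ sends $g(0)$ to $0$. We have $\psi-\id=O(\rho)$ in every $C^j$ norm. By \eqref{eq:integral} and \eqref{eq:h2}, $\psi^*S'-S'=O(\rho^{k+1})$ on $g(B_\rho)$. The map $g_\rho=\psi\circ g$ has the required properties.
\end{proof}

We have no bounds for the second and higher $t$-derivatives of $g_\rho$, so we cannot simply take its Taylor polynomial. We pass to a linear equation instead.

\begin{pro}\label{pro:log}
For each small $r>0$ there is a smooth vector field $V_r$ on $B_r$ such that, uniformly on $B_r$ as $r\to0$,
\[
  |V_r|+|DV_r|=o(1)\quad\text{and}\quad L_{V_r}S'=S-S'+o(r^k).
\]
\end{pro}

\begin{proof}
Define $\rho$ by $r=\rho^{1+1/(2k)}$ and let $N=2k(k+1)$. Then
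\[
  (r/\rho)^N=\rho^{k+1}=o(r^k).
\]
On $B_1$ put $U(z)=\rho^{-1}g_\rho(\rho z)-z$, regarded as a function with values in $\mR^d$. By Proposition \ref{pro:smooth}, $U(0)=0$, $DU\to0$ uniformly, and each $\nabla^jDU$ is bounded. By interpolation in $y$, each $\nabla^jDU$ tends to $0$ uniformly.

For a polynomial vector field $v$ on $\mR^d$ of degree at most $N$, let $\Theta(v)$ be the Taylor polynomial of degree $N$ of $\exp v-\id$ at $y=0$. The map $\Theta$ is smooth near $v=0$, and its derivative there is the identity. It is therefore a local diffeomorphism. So is its restriction to the subspace of fields vanishing at $y=0$, which it preserves. For $|t|\le1$ let $v_t$ be the small field for which $\Theta(v_t)$ is the Taylor polynomial of $U(t,\cdot)$. Then $v_t$ and $\partial_tv_t$ tend to $0$ uniformly, and $v_0(0)=0$.

The function $(\exp v_t)(y)-y-U(t,y)$ and its $t$-derivative have zero $N$-jet in $y$ along $\{y=0\}$, and their $y$-derivatives are bounded. By Taylor's theorem, this function and all its first derivatives are $O(|y|^N)$.

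Let $V=V_r$ be the vertical field $\rho\,v_{t/\rho}(y/\rho)$, and let $\phi_\lambda=\exp\lambda V$. Then $V(0)=0$, and on $B_\rho$ we have $DV=o(1)$ and $\nabla^jDV=O(\rho^{-j})$. On $B_r$, for $0\le\lambda\le1$, it follows that
\begin{equation}\label{eq:phi}
  \phi_\lambda-\id=o(r),\qquad D\phi_\lambda-I=o(1).
\end{equation}
Moreover $\|\phi_1-g_\rho\|_{C^1(B_r)}\le C(r/\rho)^N$. Put $\ell=L_VS'$. By \eqref{eq:integral} and Proposition \ref{pro:smooth},
\begin{equation}\label{eq:average}
  \int_0^1\phi_\lambda^*\ell\,\rd\lambda=\phi_1^*S'-S'=S-S'+O(\rho^{k+1})\quad\text{on }B_r .
\end{equation}

It remains to remove the average. Let $m=\sup_{B_r}|\ell|$. By \eqref{eq:lie}, $\nabla^N\ell=O(\rho^{-N})$ on $B_\rho$. So for $|t|\le r$, the function $\ell(t,\cdot)$ differs on $|y|\le2r$ by $O(\rho^{k+1})$ from a polynomial of degree less than $N$. Norms on such polynomials are equivalent. After scaling, this bounds the gradient of the polynomial on $|y|\le2r$ by $C(m+\rho^{k+1})/r$. The maps $\phi_\lambda$ are vertical, so \eqref{eq:phi} gives
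\[
  |\phi_\lambda^*\ell-\ell|\le o(1)\,m+C\rho^{k+1}\quad\text{on }B_r .
\]
By \eqref{eq:average}, a bound of the same form holds for $|\ell-(S-S')|$. Now \eqref{eq:h1} shows that $m=O(r^k)$, and therefore $\ell=S-S'+o(r^k)$.
\end{proof}

\begin{pro}\label{pro:step}
If $0$ is $k$-regular for $S'$, then $f$ has a $k$-lift at $0$.
\end{pro}

\begin{proof}
By $k$-regularity, the bundle map
\[
  j^{k+1}W(z)\longmapsto\big(j^1W(z),\ j^k(L_WS')(z)\big)
\]
has constant rank near $0$. We claim that $\big(0,\,j^k(S-S')(0)\big)$ lies in its image at $0$.

Take a linear functional that annihilates this image. Since the rank is constant, it extends to a smooth family of functionals annihilating the images at nearby points. In other words, its coefficients extend to smooth functions $\xi_\alpha,\zeta_\alpha$ such that
\[
  \sum_{|\alpha|\le1}\xi_\alpha\,\partial^\alpha W+\sum_{|\alpha|\le k}\zeta_\alpha\,\partial^\alpha(L_WS')=0
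\]
for every smooth field $W$ near $0$. Apply this identity to $V_r$ and integrate against $r^{-n}\chi(z/r)$, where $\chi$ is smooth, is supported in the interior of $B_1$, and has integral $1$. The first sum contributes $o(1)$. In the second sum, replace $L_{V_r}S'$ by $S-S'$. Integration by parts and Proposition \ref{pro:log} show that this changes the integral by $O(r^{-k})\,o(r^k)=o(1)$. Letting $r\to0$ gives
\[
  \sum_{|\alpha|\le k}\zeta_\alpha(0)\,\partial^\alpha(S-S')(0)=0,
\]
which proves the claim.

Hence there is $W=O(|z|^2)$ with $L_WS'=S-S'+O(|z|^{k+1})$. By \eqref{eq:correct}, $(\exp W)^*S'=S+O(|z|^{k+1})$. So $\exp W$ represents a $k$-lift.
\end{proof}

\section{Equivalences of a first-order structure}\label{sec:equiv}

We return to an arbitrary $C^1$ equivalence $f:M\to M'$ between smooth structures.

\begin{pro}\label{pro:dense}
For each $k$, the points at which $f$ has a $k$-lift are dense in $M$.
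\end{pro}

\begin{proof}
Fix a nonempty open subset of $M$. Let $p\ge0$ be the largest integer for which it contains a nonempty open set $\Omega$ admitting smooth submersions $t:\Omega\to\mR^p$ and $t':f(\Omega)\to\mR^p$ with $t'\circ f=t$. If $p=n$, then $f$ is smooth on $\Omega$ and there is nothing to prove. Assume $d=n-p\ge1$.

Replace $S$ by the list $(S,t,\rd t)$ on $\Omega$, and $S'$ by $(S',t',\rd t')$ on $f(\Omega)$. The map $f$ is still a $C^1$ equivalence, and a lift for the new structures is a lift for the old ones. We show by induction on $k$ that $k$-lifts for the new structures exist at a dense set of points of $\Omega$. The case $k=0$ is clear.

Let $k\ge1$. Let $x_0\in\Omega$ be $k$-regular for $S$, with $f(x_0)$ $k$-regular for $S'$. Such points are dense. By the inductive hypothesis and Lemma \ref{lem:closed}, there is a continuous field of $(k-1)$-lifts near $x_0$. Lemma \ref{lem:manifold}(i) and the maximality of $p$ show that $\fr^{k-1}_0(x_0)$ and $\fr'^{\,k-1}_0(f(x_0))$ have codimension at most $p$. They are contained in $\ker\rd t$ and $\ker\rd t'$, since $t$ and $t'$ are part of the structures. Therefore
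\begin{equation}\label{eq:transitive}
  \fr^{k-1}_0(x_0)=\ker\rd t,\qquad \fr'^{\,k-1}_0(f(x_0))=\ker\rd t' .
\end{equation}

After subtracting a constant, complete $t$ and $t'$ to coordinates $z=(t,y)$ and $(t',y')$ centered at $x_0$ and $f(x_0)$. Let $h$ represent a $(k-1)$-lift at $x_0$. Then $h^*\rd t'-\rd t=O(|z|^k)$, so $t'\circ h=t+O(|z|^{k+1})$. Without changing the $k$-jet of $h$, we may assume $t'\circ h=t$. Replace $S'$ by $h^*S'$ and $f$ by $h^{-1}\circ f$. Now $f$ is vertical, $f(0)=0$, $Df(0)=I$, and \eqref{eq:h1} holds.

By \eqref{eq:transitive} there are fields $X_i$ with $X_i(0)=\partial_{y_i}$ and $L_{X_i}S=O(|z|^k)$. In particular $\rd(X_it)=L_{X_i}\rd t=O(|z|^k)$, so the $t$-components of $X_i$ are $O(|z|^{k+1})$. Discarding them changes $L_{X_i}S$ by $O(|z|^k)$ and makes $X_i$ vertical. The fields $Y_i$ are obtained from $S'$ in the same way. Thus \eqref{eq:h2} holds, and Proposition \ref{pro:step} provides a $k$-lift at $x_0$.
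\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
By Proposition \ref{pro:dense} and Lemma \ref{lem:closed}, $f$ has a $k$-lift at every $k$-regular point. This is the first statement.

Let $x$ be regular. The $k$-lifts at $x$ form a coset of the group of $(k+1)$-jets that are tangent to the identity and fix $j^kS(x)$. This Lie group is connected by Lemma \ref{lem:unipotent}. For fixed $q$, the images of these cosets in $J^q$ form a decreasing sequence of cosets of connected Lie groups. By dimension, the sequence is eventually equal to a nonempty set $A_q$. The projections $A_{q+1}\to A_q$ are onto. Hence there is an infinite jet all of whose truncations are lifts. Borel's lemma realizes it by a smooth germ $h$.
\end{proof}

The passage from formal to analytic equivalence follows the classical prolongation and projection argument of Cartan and Kuranishi. We include it because we must keep track of $j^1f$.

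Let $\cE\subset J^q$ be a submanifold whose projection to $M$ is a submersion. Its prolongation $\cE^{(1)}\subset J^{q+1}$ is cut out by the functions vanishing on $\cE$ and their total derivatives. Its symbol at a point is the space $\fg\subset\mathrm{Sym}^q\,T^*M\otimes TM'$ of tangent vectors to $\cE$ that project to zero in $J^{q-1}$. We view $\fg$ as a space of homogeneous polynomials, and $\fg^{(1)}$ denotes the polynomials of degree $q+1$ whose first derivatives lie in $\fg$. Given a basis of the tangent space, let $\fg_{[i]}$ consist of the elements of $\fg$ that are independent of the first $i$ variables. Cartan's inequality states that
\begin{equation}\label{eq:cartan}
  \dim\fg^{(1)}\le\sum_{i=0}^{n-1}\dim\fg_{[i]} .
\end{equation}
The symbol is involutive if equality holds for some basis. All sufficiently high prolongations of a symbol are involutive; see \cite{GS} and Serre's appendix to it. We use the Cartan--K\"ahler theorem in the following form \cite[Theorems 8.1 and 9.1]{Goldschmidt67}.

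\begin{thm}\label{thm:ck}
Suppose $\cE$ is analytic, $\cE^{(1)}\to\cE$ is onto, $\dim\fg^{(1)}$ is constant, and $\fg$ is involutive at every point. Then each point of $\cE$ is the $q$-jet of an analytic solution of $\cE$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Let $x_0$ be regular. It suffices to prove the conclusion at all points near $x_0$.

By part (i), for each $k$ there are $(k+1)$-lifts at all points $x$ near $x_0$. Such a lift identifies $\fr^j_q(x)$ with $\fr'^{\,j}_q(f(x))$ for $j\le k$. Hence $f(x_0)$ is regular for $S'$. Let $h$ be a germ at $x_0$ that represents a $k$-lift for every $k$. By Lemma \ref{lem:closed}, $j^{k+1}h(x_0)$ extends to a continuous field $H_k$ of $k$-lifts. So Lemma \ref{lem:manifold}(ii) applies to $\cR^k$ at this jet.

For $k\ge q-1$, the germ of $\cR^k$ projects onto a germ of an analytic submanifold of $J^q$ at $j^qh(x_0)$. These germs decrease with $k$. By dimension, they are eventually equal to one germ $\cE_q$. The projections $\cE_{q+1}\to\cE_q\to M$ are submersions.

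We claim that $\cE_{q+1}\subset\cE_q^{(1)}$. A function vanishing on $\cE_q$ vanishes on $\cR^k$ for large $k$. By Lemma \ref{lem:manifold}(ii), it lies in the ideal generated by the equations \eqref{eq:Rk}. Its total derivatives then vanish on $\cR^{k+1}$, and so on $\cE_{q+1}$. This proves the claim.

The symbols $\fg_q$ of $\cE_q$ therefore satisfy $\fg_{q+1}\subset\fg_q^{(1)}$. At the jets of $h$, their annihilators form a graded submodule of a finitely generated module over a polynomial ring. This submodule is finitely generated, so $\fg_{q+1}=\fg_q^{(1)}$ there for all large $q$. Fix $q\ge1$ such that this equality holds and $\fg_q$ is involutive at $j^qh(x_0)$.

On $\cE_q$ we have $\dim\fg_q^{(1)}\ge\dim\cE_{q+1}-\dim\cE_q$, with equality at $j^qh(x_0)$. By upper semicontinuity, $\dim\fg_q^{(1)}$ is constant near that point. The right side of \eqref{eq:cartan} is also upper semicontinuous, so $\fg_q$ remains involutive nearby. The map $\cE_q^{(1)}\to\cE_q$ is onto there, because $\cE_{q+1}\to\cE_q$ is a submersion. Thus Theorem \ref{thm:ck} applies to a small representative of $\cE_q$.

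The solutions of $\cE_q$ are equivalences, since $\cE_q$ projects into $\cR^0$. Fix $k$ so large that $\cE_q$ is the projection of $\cR^k$. For $x$ near $x_0$, the jet $H_k(x)$ projects to a point of $\cE_q$ lying over $j^1f(x)$. An analytic solution through that point is the required germ.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cr}]
The CR bundles are analytic structures whose type is a Grassmannian of $\mC^n$, with $n=\dim M$. Theorem \ref{thm:main}(ii) gives real-analytic CR diffeomorphisms between the germs. Real-analytic CR functions extend holomorphically \cite[Corollary 1.7.13]{BER}. Applying this to such a diffeomorphism and its inverse, we get a biholomorphism between the smallest complex submanifolds containing the two germs. It extends to a local biholomorphism of $\mC^N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flat}]
The structure takes its values in a single orbit of $\GL_n(\mR)$. It is therefore a smooth $G$-structure, where $G$ is the stabilizer of the constant value. Apply Theorem \ref{thm:main}(i) to the inverse of the chart, with the constant structure as source. Every point of the source is regular, by translation invariance. So the $G$-structure agrees with the flat one to infinite order at each point, in suitable smooth coordinates. The integrability theorem for flat pseudogroups \cite{Goldschmidt78,Molino} states that a smooth $G$-structure with this property is locally equivalent to the flat one by smooth maps.
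\end{proof}

\begin{rem}
Regularity of the point cannot be dropped from Theorem \ref{thm:main}, as a classical resonance shows. The $C^1$-diffeomorphism $(u,v)\mapsto(u,\,v-u^2\log|u|)$ carries $u\partial_u+(2v+u^2)\partial_v$ to $u\partial_u+2v\partial_v$. The $2$-jets of these fields at the origin are not equivalent.
\end{rem}

\begin{rem}
For general smooth structures we obtain formal equivalence only. We do not know whether a $C^1$ equivalence forces a smooth one near generic points. Continuity of $Df$ is used to make \eqref{eq:flow} parabolic, and the proof does not cover bi-Lipschitz equivalences.
\end{rem}

\begin{thebibliography}{10}

\bibitem{Austin}
A.~D. Austin.
\newblock The contact mappings of a flat $(2,3,5)$-distribution.
\newblock arXiv preprint, 2020.

\bibitem{Avila}
A.~Avila.
\newblock On the regularization of conservative maps.
\newblock {\em Acta Math.}, 205:5--18, 2010.

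\bibitem{BER}
M.~S. Baouendi, P.~Ebenfelt, and L.~P. Rothschild.
\newblock {\em Real submanifolds in complex space and their mappings}.
\newblock Princeton University Press, Princeton, NJ, 1999.

\bibitem{BRZ}
M.~S. Baouendi, L.~P. Rothschild, and D.~Zaitsev.
\newblock Equivalences of real submanifolds in complex space.
\newblock {\em J. Differential Geom.}, 59:301--351, 2001. arXiv:math/0002186.

\bibitem{Brockett}
R.~W. Brockett.
\newblock Dynamical systems that sort lists, diagonalize matrices, and solve linear programming problems.
\newblock {\em Linear Algebra Appl.}, 146:79--91, 1991.

\bibitem{CH}
E.~Calabi and P.~Hartman.
\newblock On the smoothness of isometries.
\newblock {\em Duke Math. J.}, 37:741--750, 1970.

\bibitem{Cartan}
\'E.~Cartan.
\newblock Les sous-groupes des groupes continus de transformations.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup. (3)}, 25:57--194, 1908.

\bibitem{Goldschmidt67}
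H.~Goldschmidt.
\newblock Integrability criteria for systems of nonlinear partial differential equations.
\newblock {\em J. Differential Geom.}, 1:269--307, 1967.

\bibitem{Goldschmidt78}
H.~Goldschmidt.
\newblock The integrability problem for {L}ie equations.
\newblock {\em Bull. Amer. Math. Soc.}, 84:531--546, 1978.

\bibitem{GS}
V.~W. Guillemin and S.~Sternberg.
\newblock An algebraic model of transitive differential geometry.
\newblock {\em Bull. Amer. Math. Soc.}, 70:16--47, 1964.

\bibitem{KL}
I.~Kossovskiy and B.~Lamel.
\newblock On the analyticity of {CR}-diffeomorphisms.
\newblock arXiv:1408.6711, 2014.

\bibitem{Lelmi}
J.~Lelmi.
\newblock On the smoothness of $C^1$-contact maps in $C^\infty$-rigid {C}arnot groups.
\newblock arXiv:2006.06772, 2020.

\bibitem{Malgrange}
B.~Malgrange.
\newblock Sur le probl\`eme d'\'equivalence de {C}artan.
\newblock {\em Ann. Fac. Sci. Toulouse Math. (6)}, 26(5):1087--1136, 2017.

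\bibitem{Molino}
P.~Molino.
\newblock {\em Th\'eorie des $G$-structures: le probl\`eme d'\'equivalence}, volume 588 of {\em Lecture Notes in Math.}
\newblock Springer, Berlin, 1977.

\bibitem{OW}
A.~Ottazzi and B.~Warhurst.
\newblock Contact and 1-quasiconformal maps on {C}arnot groups.
\newblock {\em J. Lie Theory}, 21(4):787--811, 2011.

\bibitem{Simon}
M.~Simon.
\newblock Deformation of $C^0$ {R}iemannian metrics in the direction of their {R}icci curvature.
\newblock {\em Comm. Anal. Geom.}, 10:1033--1074, 2002.

\bibitem{Taylor}
M.~E. Taylor.
\newblock {\em Partial differential equations III. Nonlinear equations}.
\newblock Springer, New York, second edition, 2011.

\bibitem{Zehnder}
E.~Zehnder.
\newblock Note on smoothing symplectic and volume preserving diffeomorphisms.
\newblock In {\em Geometry and topology}, volume 597 of {\em Lecture Notes in Math.}, pages 828--854. Springer, Berlin, 1977.

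\end{thebibliography}

\end{document}
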